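\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand\id{\mathop{\rm id}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}

\begin{document}

\title[Completely positive maps and the Kirchberg conjecture]{Completely Positive Maps, Nuclearity and the Failure of the Kirchberg Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a dichotomy for unital completely positive maps from an
arbitrary unital C*-algebra $\cl A$ into $C^*(F_\infty)$. Either the map
is weakly nuclear in the regular representation, or it yields an
approximate factorization of the identity of $C^*(F_\infty)$ through
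matrix algebras over $\cl A$. Together with the negative solution of the
Kirchberg conjecture, this shows that the first alternative always holds
when $\cl A$ is QWEP. It also shows that a positive definite multiplier
on a free group carries the minimal tensor product with $C^*(F_\infty)$
to the maximal one only if it is tempered. We apply the dichotomy to
non-amenable groups without free subgroups. The full C*-algebras of
the free Burnside groups of large odd exponent, of the residually finite
groups of positive rank gradient, and of Monod's piecewise projective
groups are neither QWEP nor exact. In particular, they do not have the WEP.
\end{abstract}

\maketitle

\section{Introduction}

The Kirchberg conjecture \cite{ki} asserted that the full C*-algebra
$C^*(F_\infty)$ of the free group has the weak expectation property
(WEP). Kavruk, Paulsen, Todorov and Tomforde \cite{kptt} recast it in
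terms of operator systems. They showed that the minimal and maximal
tensor products of an operator system with $C^*(F_\infty)$ agree
exactly when the system has the double commutant expectation property
(DCEP). The conjecture was disproved by Ji, Natarajan, Vidick, Wright
and Yuen \cite{mip}. In this paper we ask how far this failure
spreads, both to other maps than the identity of $C^*(F_\infty)$ and
to other groups than the free ones.

The closest earlier result is due to Roydor \cite[Theorem A.mb]{ro}. He
proved that the identity of $C^*(F_\infty)$ factors approximately
through every separable unital non-nuclear C*-algebra with the lifting
property, so that no such algebra has the WEP. See \cite{dt} and
\cite{zdt} for related work. Our main result, Theorem \ref{th_main},
makes no lifting assumption on the algebra. It starts from a single
unital completely positive map $\Phi:\cl A\to C^*(F_\infty)$ whose
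composition with the regular representation is not weakly nuclear.
However slight this failure of nuclearity may be, we build from $\Phi$
an approximate factorization of the identity of $C^*(F_\infty)$ through
matrix algebras over $\cl A$.

The proof has two steps. In Section \ref{s_hom} we amplify the failure
of nuclearity. This produces an element, supported on the words of one
length, whose norm collapses as soon as the words are sorted by their
initial segments. In Section \ref{s_main} we mark a sparse random set of
edges of a finite Cayley graph with prescribed unitaries. The collapse
gives a variance estimate, which allows us to recover each of these
unitaries from a contraction in a matrix algebra over $\cl A$. Bernoulli
variables, finite quotients and Fell's absorption principle are also
used in \cite[Section 2]{ro}, where the random unitaries are taken in
$\cl A^{**}$ rather than in the target algebra.

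In Section \ref{s_kc} we deduce that $\Phi\otimes\id_{\cl T}$ can pass
from the minimal to the maximal tensor product only if the operator
system $\cl T$ has the DCEP, and that $\cl A$ is not a quotient of a
C*-algebra with the WEP. We also determine the positive definite
multipliers on a free group for which the conclusion of the Kirchberg
conjecture survives. They are precisely the tempered ones.

Finally, we turn to groups. If $G$ contains $F_2$, then $C^*(G)$ fails
the WEP as an immediate consequence of \cite{mip}. For non-amenable
groups without free subgroups this argument is unavailable. In Section
\ref{s_groups} we obtain the required map $\Phi$ from an invariant
random forest, borrowing an idea that Epstein and Monod \cite{em} used
for Dixmier's unitarizability problem. This covers the free Burnside
groups of odd exponent at least $665$ and the residually finite groups
of positive rank gradient. A cocycle of germs does the same for Monod's
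groups. We do not settle whether $C^*(G)$ fails the WEP for every
non-amenable group. Nor do we give a new disproof of the Kirchberg
conjecture: the factorization theorem is independent of \cite{mip}, but
the statements that deny the WEP or QWEP rely on it.

\section{Preliminaries}\label{s_prel}

In this section we fix our notation and recall the results that we
shall quote. All C*-algebras are unital, and we abbreviate ``unital
completely positive'' to u.c.p. The algebraic tensor product is denoted
by $\odot$. We refer to \cite{kptt} for operator system tensor products
and to \cite{la} for Hilbert C*-modules.

Throughout, $F=F_\infty$ is the free group on $s_1,s_2,\dots$, and
$\cl C=C^*(F)$. We regard the group algebra $\bb C[F]$ as a subalgebra
of $\cl C$, and write $\tau$ for the trace on $\cl C$ with $\tau(w)=0$
for $w\ne e$. The left and right regular representations on $\ell^2(F)$
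are given by $\lambda_w\delta_g=\delta_{wg}$ and
$\rho_w\delta_g=\delta_{gw^{-1}}$. We put $L(F)=\lambda(F)''$, so that
$L(F)'=\rho(F)''$. For $z=\sum_w z_w\otimes w\in\cl A\odot\bb C[F]$ we set
\[
\|z\|_{\min}=\Big\|\sum_w z_w\otimes\lambda_w\Big\|_{\cl A\otimes_{\min}C^*_r(F)} .
\]

An operator system $\cl T$ has the {\bf DCEP} if, whenever
$\cl T\subseteq\cl B(K)$ as an operator system, some completely positive
map $\cl B(K)\to\cl T''$ fixes $\cl T$. For C*-algebras this is the WEP.
By \cite[Lemma 7.5 and Theorem 7.6]{kptt},
\begin{equation}\label{eq_dcep}
\cl T\mbox{ has the DCEP}\quad\Longleftrightarrow\quad
\cl C\otimes_{\min}\cl T=\cl C\otimes_{\max}\cl T .
\end{equation}
A C*-algebra is {\bf QWEP} if it is a quotient of a C*-algebra with the
WEP. This class is closed under $\ell^\infty$-products. It also contains
every C*-subalgebra $\cl B$ of a QWEP algebra $\cl D$ for which the
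inclusion $\cl B\to\cl B^{**}$ extends to a u.c.p.\ map on $\cl D$
(see \cite{ki} or \cite[Proposition 4.1]{oz}). By Kirchberg's
equivalences \cite{ki}, the negative solution of the Connes embedding
problem in \cite{mip} may be stated as follows.

\begin{thm}[Ji--Natarajan--Vidick--Wright--Yuen]\label{th_mip}
The C*-algebra $\cl C$ is not QWEP. In particular, it does not have the WEP.
\end{thm}

A u.c.p.\ map $\phi$ from $\cl A$ into a von Neumann algebra
$\cl M\subseteq\cl B(K)$ is {\bf weakly nuclear} if it is a
point-ultraweak limit of compositions of u.c.p.\ maps
$\cl A\to M_k\to\cl M$. By a theorem of Kirchberg
\cite[Theorem 3.8.5]{bo}, this holds if and only if the map
$a\otimes x\mapsto\phi(a)x$ on $\cl A\odot\cl M'$ is contractive for the
minimal norm.

\begin{lemma}\label{l_nuc}
Let $\Phi:\cl A\to\cl C$ be a u.c.p.\ map. Then
$\lambda\circ\Phi:\cl A\to L(F)$ is weakly nuclear if and only if
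\begin{equation}\label{eq_nuc}
\Big\|\sum_w\lambda(\Phi(z_w))\rho_w\Big\|\le\|z\|_{\min}
\quad\mbox{for all } z\in\cl A\odot\bb C[F].
\end{equation}
In this case $\big|\sum_w\tau(\Phi(z_w)w^{-1})\big|\le\|z\|_{\min}$ for all such $z$.
\end{lemma}
\begin{proof}
Since $\lambda$ and $\rho$ are unitarily equivalent, (\ref{eq_nuc}) is
the restriction of Kirchberg's condition to $\cl A\odot\rho(\bb C[F])$.
For the converse, recall from \cite{dch} that there are complete
contractions $T_\nu:L(F)'\to\rho(\bb C[F])$ that converge to the identity
of $L(F)'$ in the point-ultraweak topology. Given
$u\in\cl A\odot L(F)'$, apply (\ref{eq_nuc}) to $(\id\otimes T_\nu)(u)$
and pass to the limit. The last assertion follows by applying the
vector state of $\delta_e$.
\end{proof}

Let $\Phi:\cl A\to\cl C$ be a u.c.p.\ map. By the
Stinespring construction for Hilbert modules \cite[Chapter 5]{la}, there
are a right Hilbert $\cl C$-module $E$, a unital representation of
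$\cl A$ by adjointable operators on $E$, and a vector $\zeta\in E$, such that
$\Phi(a)=\langle\zeta,a\zeta\rangle$ and the linear span $E_0$ of
$\cl A\zeta\cl C$ is dense in $E$. For $\eta\in E^n$ put
\[
\|\eta\|_2=\tau(\langle\eta,\eta\rangle)^{1/2},
\]
and let $H$ be the Hilbert space obtained from $(E,\|\cdot\|_2)$ by
separation and completion. Since $\tau$ is a trace,
$\eta\mapsto\eta w^{-1}$ defines a unitary representation of $F$ on $H$,
and it commutes with the action of $\cl A$. Thus each
$z\in M_{n,n'}(\cl A)\odot\bb C[F]$ acts from $H^{n'}$ to $H^n$ by
\[
z\eta=\sum_w z_w\,\eta\,w^{-1},
\]
compatibly with products and adjoints. We denote the norm of this
operator by $\|z\|_H$. The isometry $\delta_g\mapsto\zeta g$ from
$\ell^2(F)$ into $H$ compresses $z\in\cl A\odot\bb C[F]$ to the operator
on the left of (\ref{eq_nuc}). Consequently, if $\lambda\circ\Phi$ is not
weakly nuclear, then
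\begin{equation}\label{eq_gap}
\|z\|_H>\|z\|_{\min}\quad\mbox{for some } z\in\cl A\odot\bb C[F].
\end{equation}

\section{Homogeneous Elements}\label{s_hom}

In this section and the next, $\Phi:\cl A\to\cl C$ is a u.c.p.\ map such
that $\lambda\circ\Phi$ is not weakly nuclear, and $E$ and $H$ are as
above. Our first task is to replace the element in (\ref{eq_gap}) by a
more useful one.

Call $y\in M_{n,n'}(\cl A)\odot\bb C[F]$ {\bf homogeneous of degree} $m$
if $y_w=0$ unless the reduced word $w$ has length $m$. For a reduced word
$v$ we write
\[
y^v=\sum_{w\text{ begins with }v}y_w\otimes w .
\]

\begin{prop}\label{p_hom}
There is a constant $C$ with the following property. For infinitely many
$m$ there exist $n\in\bb N$ and a homogeneous element
$y\in M_n(\cl A)\odot\bb C[F]$ of degree $m$ such that $\|y\|_H=1$ and,
for every $\eta\in H^n$,
\begin{equation}\label{eq_hom}
\sum_{v\ne e}\|y^v\eta\|_2^2\le C\|\eta\|_2^2
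\quad\mbox{and}\quad
\sum_{v\ne e}\|(y^*)^v\eta\|_2^2\le C\|\eta\|_2^2 .
\end{equation}
\end{prop}

The sums in (\ref{eq_hom}) run over initial segments of all the lengths
$1,\dots,m$, while $C$ does not depend on $m$.

Fix $z$ as in (\ref{eq_gap}). After replacing it by a multiple of
$z^*z$, we may assume that $z=z^*$, $\|z\|_{\min}=1$ and
$\|z\|_H=\beta>1$. Choose a non-empty finite set $S$ of free generators and
$L\ge1$ so that $z$ is supported on words in $S\cup S^{-1}$ of length at
most $L$. Let $W_m$ be the finite set of reduced words in $S\cup S^{-1}$
of length $m$. For $y$ supported on $W_m$, put
\[
[y]=\max_{0\le l\le m}\big\|(y_{gh})_{g\in W_l,\,h\in W_{m-l}}\big\| .
\]
Note that $y_{gh}=0$ whenever cancellation occurs in the product $gh$.
These are the matrices that appear in Buchholz's operator valued form
\cite{bu} of Haagerup's inequality \cite{ha}, although we shall not need
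that inequality here. Clearly $[y^*]=[y]$. Let
\[
\kappa(m)=\sup\{\|y\|_H : y\mbox{ is supported on }W_m,\ [y]\le1\},
\]
where rectangular matrices over $\cl A$ of all sizes are allowed as
coefficients. Since $\|y_w\|\le[y]$, we have $\kappa(m)\le|W_m|<\infty$.

\begin{lemma}\label{l_growth}
There exists $b>1$ such that the sequence $b^{-m}\kappa(m)$ is unbounded.
\end{lemma}
\begin{proof}
Let $x=z^N$ and let $x^{(m)}$ be its homogeneous part of degree $m$. We
claim that $[x^{(m)}]\le2$. The matrix
$X=(x_{gh})_{g\in W_l,h\in W_{m-l}}$ is a submatrix of the matrix of
$\sum_w x_w\otimes\lambda_w$, namely the one with rows $\delta_g$ and
columns $\delta_{h^{-1}}$. Hence $\|X\|\le1$. Cancellation occurs in $gh$
exactly when, for some letter $t$, the word $g$ ends with $t$ and $h$
begins with $t^{-1}$. The corresponding entries form a block diagonal
part of $X$, with one block for each $t$, and so this part has norm at
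most $1$. Subtracting it leaves the matrix $(x^{(m)}_{gh})$, and the
claim follows. Therefore
\[
\beta^N=\|z^N\|_H\le 2\sum_{m=0}^{LN}\kappa(m),\qquad N\in\bb N .
\]
Any $b>1$ with $b^L<\beta$ now has the required property.
\end{proof}

\begin{lemma}\label{l_prefix}
If $y$ is supported on $W_m$ and $1\le j\le m$, then for every vector $\eta$
\[
\sum_{v\in W_j}\|y^v\eta\|_2^2\le\kappa(m-j)^2\,[y]^2\,\|\eta\|_2^2 .
\]
\end{lemma}
\begin{proof}
For $h\in W_{m-j}$ let $y'_h$ be the column $(y_{vh})_{v\in W_j}$, and put
$y'=\sum_h y'_h\otimes h$. We have
$y^v=(1\otimes v)\sum_{h\in W_{m-j}}y_{vh}\otimes h$, and $1\otimes v$
acts unitarily. Thus the left hand side equals $\|y'\eta\|_2^2$. The
$l$-th matrix in the definition of $[y']$ has the entry $y_{vgh}$ in row
$(v,g)\in W_j\times W_l$ and column $h\in W_{m-j-l}$. The rows for which
$vg$ is not reduced vanish, and the remaining rows form the $(j+l)$-th
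matrix of $y$. Hence $[y']\le[y]$, and the result follows from the
definition of $\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p_hom}]
By Lemma \ref{l_growth}, there are infinitely many $m\ge1$ at which
$b^{-m}\kappa(m)$ exceeds all of its earlier values. For such $m$ we have
$\kappa(m)>0$ and $\kappa(m-j)\le b^{-j}\kappa(m)$ for $1\le j\le m$.
Choose $y$ supported on $W_m$ with $\|y\|_H=1$ and $[y]\le2/\kappa(m)$.
By adding zero rows or columns we may take its coefficients to be square.
Lemma \ref{l_prefix}, applied to $y$ and to $y^*$, gives (\ref{eq_hom})
with $C=4\sum_{j\ge1}b^{-2j}$.
\end{proof}

\section{Factorization of the Identity of $C^*(F_\infty)$}\label{s_main}

In this section we prove the main theorem. It will be useful to record
how the maps that we construct depend on $\Phi$.

\begin{defn}
A map $\Theta:M_k(\cl A)\to\cl C$ is {\bf built from} $\Phi$ if there are
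$K\in\bb N$, $a\in M_{k,K}(\cl A)$ and a completely positive map
$R:M_K(\cl C)\to\cl C$ such that $\Theta(x)=R(\Phi^{(K)}(a^*xa))$ for
all $x\in M_k(\cl A)$.
\end{defn}

\begin{thm}\label{th_main}
Let $\cl A$ be a unital C*-algebra and let
$\Phi:\cl A\to C^*(F_\infty)$ be a u.c.p.\ map such that
$\lambda\circ\Phi:\cl A\to L(F_\infty)$ is not weakly nuclear. Then there
are unital $*$-homomorphisms $\alpha_\nu$ and u.c.p.\ maps $\Theta_\nu$
built from $\Phi$,
\[
C^*(F_\infty)\xrightarrow{\ \alpha_\nu\ }M_{k_\nu}(\cl A)
\xrightarrow{\ \Theta_\nu\ }C^*(F_\infty),\qquad\nu\in\bb N,
\]
such that $\Theta_\nu\circ\alpha_\nu$ converges to the identity in the
point-norm topology.
\end{thm}

We begin with the variance estimate. Given integers $m\ge2$ and $r\ge1$,
a {\bf random color} will mean a random element of
$\{0,\pm1,\dots,\pm r\}$ that takes each non-zero value with probability
$1/(2rm)$, and hence the value $0$ with probability $\theta=1-1/m$. For
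$i\ne0$, a sequence of $m$ colors has {\bf type} $i$ if one of its terms
is $i$ and all the others are $0$. For independent random colors this
happens with probability $q=\theta^{m-1}/(2r)$.

\begin{lemma}\label{l_var}
Let $W$ be a finite set of reduced words of length $m$, and attach
independent random colors to the non-empty words $v$ that are initial
segments of elements of $W$. Fix $i\ne0$. For $w\in W$, let $f_w=1/q$ if
the colors of the $m$ initial segments of $w$ form a sequence of type
$i$, and let $f_w=0$ otherwise. Then $\bb E f_w=1$ and, for any vectors
$\eta_w$ in a Hilbert space,
\[
\bb E\,\Big\|\sum_{w\in W}(f_w-1)\eta_w\Big\|^2\le
\frac{28r}{m}\sum_{v\ne e}\Big\|\sum_{w\text{ begins with }v}\eta_w\Big\|^2 .
\]
\end{lemma}
\begin{proof}
Suppose that the longest common initial segment of $w$ and $w'$ has
length $j$. If both sequences have type $i$, then the color $i$ occurs
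either once in the common part, or once in each of the two remaining
parts. With $\gamma=1/(2rm)$, the probability of this is
\[
j\gamma\,\theta^{2m-j-1}+(m-j)^2\gamma^2\,\theta^{2m-j-2}.
\]
Dividing by $q^2$, we obtain $\bb E(f_wf_{w'})=h(j)$, where
\[
h(j)=\theta^{-j}B(j),\qquad B(j)=2r\theta\,\frac jm+\Big(1-\frac jm\Big)^2 .
\]
We have $h(0)=1$. For $1\le j\le m$ we have $\theta^{-j}\le4$,
$0\le B(j)\le2r+1$ and $|B(j)-B(j-1)|\le(2r+2)/m$. Hence
\[
|h(j)-h(j-1)|=\Big|\frac{\theta^{-j}}{m}B(j)+\theta^{1-j}\big(B(j)-B(j-1)\big)\Big|
\le\frac{16r+12}{m}\le\frac{28r}{m}.
\]
The covariance $h(j)-h(0)$ of $f_w$ and $f_{w'}$ is the sum of the numbers
$h(|v|)-h(|v|-1)$ over the common non-empty initial segments $v$ of $w$
and $w'$. The expectation in the statement therefore equals
\[
\sum_{v\ne e}\big(h(|v|)-h(|v|-1)\big)\Big\|\sum_{w\text{ begins with }v}\eta_w\Big\|^2 ,
\]
and the lemma follows.
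\end{proof}

\begin{prop}\label{p_unit}
Let $u_1,\dots,u_r$ be unitaries in $\cl C$ with $u_1=1$, and let
$\epsilon>0$. Then there are $k\in\bb N$, contractions
$x_1,\dots,x_r\in M_k(\cl A)$ and a u.c.p.\ map
$\Theta:M_k(\cl A)\to\cl C$, built from $\Phi$, such that
$\|\Theta(x_i)-u_i\|<\epsilon$ for every $i$.
\end{prop}
\begin{proof}
Put $u_0=1$ and $u_{-i}=u_i^*$. Fix $0<\delta<1/2$. Choose $m\ge2$, $n$
and $y$ as in Proposition \ref{p_hom}, with $m$ so large that
\begin{equation}\label{eq_m}
(1+28rC)/m<\delta^2 .
\end{equation}
Since $\|y\|_H=1$, there are $\xi,\xi'\in E_0^n$ with
$\|\xi\|_2=\|\xi'\|_2=1$ such that the inner product of $y\xi$ and $\xi'$
in $H^n$ has real part greater than $1-1/(2m)$. Then
\begin{equation}\label{eq_sing}
\|y\xi-\xi'\|_2^2<1/m\quad\mbox{and}\quad\|y^*\xi'-\xi\|_2^2<1/m .
\end{equation}
These data remain fixed for the rest of the proof.

\smallskip
\noindent{\it Step 1: colored Cayley graphs.}
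Since $F$ is countable and residually finite, it has a sequence of finite
quotients in which every $w\ne e$ is eventually non-trivial. We let $Q$
run through this sequence, and all limits below are taken along it. For
$p\in Q$ and $w\in F$ we write $pw$ for the product of $p$ with the image
of $w$.

Recall that $y$ involves only the generators in the finite set $S$. Let
$\chi(p,s)$, for $(p,s)\in Q\times S$, be independent random colors. We
write $\Omega$ for the finite set of all colorings $\chi$, and
$\bb P(\chi)$ for the probability of $\chi$. Put $\chi(p,s)=0$ for the
generators $s\notin S$, and put $\chi(p,s^{-1})=-\chi(ps^{-1},s)$ for
every generator $s$. The {\it color sequence} of a pair $(p,w)$, where
$w=t_1\cdots t_l$ is a reduced word, is
\[
\chi(p,t_1),\ \chi(pt_1,t_2),\ \dots,\ \chi(pt_1\cdots t_{l-1},t_l).
\]
If this sequence is $d_1,\dots,d_l$, let $c_\chi(p,w)=u_{d_1}\cdots u_{d_l}$.

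Let $M_Q$ be the matrix algebra with matrix units $E_{p,p'}$, $p,p'\in Q$.
The unitaries $\sigma_\chi(s)=\sum_pE_{p,ps}\otimes u_{\chi(p,s)}$
determine a unital $*$-homomorphism $\sigma_\chi:\cl C\to M_Q(\cl C)$, and
\[
\sigma_\chi(w)=\sum_{p\in Q}E_{p,pw}\otimes c_\chi(p,w),\qquad w\in F .
\]
The diagonal entries of $\sigma_\chi(w)$ vanish as soon as $w$ is
non-trivial in $Q$. Since $\bb C[F]$ is dense in $\cl C$, it follows that
\begin{equation}\label{eq_diag}
\lim_Q\ \max_{\chi,p}\|\sigma_\chi(c)_{p,p}-\tau(c)1\|=0\quad\mbox{for every }c\in\cl C .
\end{equation}

\smallskip
\noindent{\it Step 2: a Hilbert module.}
Let $\cl C^Q$ be the Hilbert $\cl C$-module of columns, with standard
basis $(e_p)_{p\in Q}$, and form the interior tensor product
$E_\chi=E^n\otimes_{\sigma_\chi}\cl C^Q$. It carries a representation of
$M_n(\cl A)$, and
\begin{equation}\label{eq_inner}
\langle\eta\otimes e_p,\eta'\otimes e_{p'}\rangle=\sigma_\chi(\langle\eta,\eta'\rangle)_{p,p'} .
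\end{equation}
Since $\sigma_\chi(w)e_{pw}=e_p\,c_\chi(p,w)$, we also have
\begin{equation}\label{eq_fell}
\eta\otimes e_{pw}=(\eta w^{-1}\otimes e_p)\,c_\chi(p,w).
\end{equation}
The C*-algebra $\cl D=\bigoplus_{\chi\in\Omega}M_Q(M_n(\cl A))$ acts by
matrix multiplication on the Hilbert $\cl C$-module
$\cl E=\bigoplus_{\chi\in\Omega}\bigoplus_{p\in Q}E_\chi$. For
$\eta\in E^n$, define $J\eta\in\cl E$ by
\[
(J\eta)_{\chi,p}=\Big(\frac{\bb P(\chi)}{|Q|}\Big)^{1/2}\,\eta\otimes e_p .
\]
By (\ref{eq_diag}) and (\ref{eq_inner}), for all $Q$ far enough along the
sequence,
\begin{equation}\label{eq_unit}
\|\langle J\xi,J\xi\rangle-1\|<\delta\quad\mbox{and}\quad
\|\langle J\xi',J\xi'\rangle-1\|<\delta .
\end{equation}

\smallskip
\noindent{\it Step 3: isolating one unitary.}
For $i\ne0$ and $|w|=m$, let $f_i(\chi,p,w)$ equal $1/q$ if the color
sequence of $(p,w)$ has type $i$, and $0$ otherwise. For $1\le i\le r$
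define
\[
Y_i=\bigoplus_{\chi\in\Omega}\ \sum_{p\in Q}\sum_w f_i(\chi,p,w)\,E_{p,pw}\otimes y_w\ \in\cl D .
\]
We claim that, for all $Q$ far enough along the sequence,
\begin{equation}\label{eq_Y}
\|Y_iJ\xi-(J\xi')u_i\|<\delta\quad\mbox{and}\quad
\|Y_i^*J\xi'-(J\xi)u_i^*\|<\delta .
\end{equation}

If $f_i(\chi,p,w)\ne0$, then $c_\chi(p,w)=u_i$. So (\ref{eq_fell}) shows
that the $(\chi,p)$ coordinate of $Y_iJ\xi-(J\xi')u_i$ is
\[
\Big(\frac{\bb P(\chi)}{|Q|}\Big)^{1/2}(\eta_{\chi,p}\otimes e_p)\,u_i,
\quad\mbox{where}\quad
\eta_{\chi,p}=\sum_wf_i(\chi,p,w)\,y_w\xi w^{-1}-\xi' .
\]
The function $f_i$ takes two values and $y$ has finite support. Hence the
vectors $\eta_{\chi,p}$ all lie in one finite subset of $E^n$ that does
not depend on $Q$. By (\ref{eq_diag}) and (\ref{eq_inner}),
\begin{equation}\label{eq_avg}
\|Y_iJ\xi-(J\xi')u_i\|^2\le\frac1{|Q|}\sum_{p\in Q}\bb E\,\|\eta_{\chi,p}\|_2^2+o(1).
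\end{equation}

The initial segments of the words in the support of $y$ form a finite
subtree of the Cayley tree of $F$, and eventually the quotient map is
injective on it. Then, for fixed $p$, different edges of this subtree
receive their colors from different coordinates of $\chi$, up to a sign
that does not affect the distribution. Thus Lemma \ref{l_var} applies to
$f_w=f_i(\chi,p,w)$ and the vectors $y_w\xi w^{-1}\in H^n$. The mean of
$\eta_{\chi,p}$ is $y\xi-\xi'$, and so (\ref{eq_hom}) and (\ref{eq_sing})
give
\[
\bb E\,\|\eta_{\chi,p}\|_2^2\le\|y\xi-\xi'\|_2^2+\frac{28r}{m}\sum_{v\ne e}\|y^v\xi\|_2^2
\le\frac{1+28rC}{m}.
\]
With (\ref{eq_m}) and (\ref{eq_avg}), this proves the first inequality in
(\ref{eq_Y}).

The color sequence of $(pw,w^{-1})$ is obtained from that of $(p,w)$ by
reversing the order and changing the signs. Therefore
$f_i(\chi,p,w)=f_{-i}(\chi,pw,w^{-1})$, which means that $Y_i^*$ is given
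by the same formula as $Y_i$, with $y^*$ and $-i$ in place of $y$ and
$i$. The same argument, with $\xi$ and $\xi'$ interchanged, proves the
second inequality. From now on we fix a quotient $Q$ for which
(\ref{eq_unit}) holds and (\ref{eq_Y}) holds for $i=1,\dots,r$.

\smallskip
\noindent{\it Step 4: passing to contractions.}
The norm of $Y_i$ may be large. Consider
\[
Z_i=\begin{pmatrix}0&Y_i\\Y_i^*&0\end{pmatrix}\in M_2(\cl D),
\qquad
\omega_i=\begin{pmatrix}(J\xi')u_i\\J\xi\end{pmatrix}\in\cl E\oplus\cl E .
\]
By (\ref{eq_Y}), $\|Z_i\omega_i-\omega_i\|<2\delta$. The function
$g(t)=\max(-1,\min(t,1))$ satisfies $(g(t)-1)^2\le(t-1)^2$, and hence
$\|g(Z_i)\omega_i-\omega_i\|<2\delta$. Since $g$ is odd, the diagonal
entries of $g(Z_i)$ vanish. Its upper right entry is therefore a
contraction $V_i\in\cl D$ with
\[
\|V_iJ\xi-(J\xi')u_i\|<2\delta .
\]
Put $x_i=V_1^*V_i$. Since $u_1=1$, the last inequality and
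(\ref{eq_unit}) show that
\[
\langle J\xi,x_iJ\xi\rangle=\langle V_1J\xi,V_iJ\xi\rangle=u_i+O(\delta)
\]
in norm, with an absolute constant.

Regard $\cl D$ as a block diagonal subalgebra of $M_k(\cl A)$, where
$k=n|Q||\Omega|$, and let $P:M_k(\cl A)\to\cl D$ be the compression to the
diagonal blocks. With $d=\langle J\xi,J\xi\rangle$, define
\[
\Theta(x)=d^{-1/2}\langle J\xi,P(x)J\xi\rangle\,d^{-1/2}.
\]
This map is u.c.p., and $\|\Theta(x_i)-u_i\|<\epsilon$ if $\delta$ was
chosen small enough.

It remains to check that $\Theta$ is built from $\Phi$. Write
$\xi=\sum_{j=1}^Ka_j\zeta c_j$, with columns $a_j\in\cl A^n$ and
$c_j\in\cl C$. If $a=(a_1,\dots,a_K)$ and $c$ is the column of the $c_j$,
then the map $\Phi_\xi(x)=\langle\xi,x\xi\rangle$ on $M_n(\cl A)$ is given
by $\Phi_\xi(x)=c^*\Phi^{(K)}(a^*xa)c$. By (\ref{eq_inner}), $\Theta$ is
the amplification of $\Phi_\xi$ to matrices indexed by $\Omega\times Q$,
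followed by the completely positive map
\[
X\longmapsto d^{-1/2}\Big(\sum_{\chi\in\Omega}\frac{\bb P(\chi)}{|Q|}
\sum_{p,p'\in Q}\sigma_\chi\big(X_{(\chi,p),(\chi,p')}\big)_{p,p'}\Big)d^{-1/2}
\]
from $M_{\Omega\times Q}(\cl C)$ to $\cl C$. This is the required form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
Apply Proposition \ref{p_unit} to the unitaries $1,s_1,\dots,s_\nu$ with
$\epsilon=1/\nu$. For $j\le\nu$, let $\alpha_\nu(s_j)$ be the unitary
\[
\begin{pmatrix}x&(1-xx^*)^{1/2}\\(1-x^*x)^{1/2}&-x^*\end{pmatrix}\in M_{2k}(\cl A),
\qquad x=x_{j+1},
\]
and let $\alpha_\nu(s_j)=1$ for $j>\nu$. Let $\Theta_\nu$ be the
compression to the upper left corner followed by $\Theta$. It is u.c.p.\
and built from $\Phi$, and $\Theta_\nu(\alpha_\nu(s_j))\to s_j$ in norm
for each $j$. The sequence $(\Theta_\nu\circ\alpha_\nu)$ thus defines a
u.c.p.\ map $\cl C\to\ell^\infty(\cl C)/c_0(\cl C)$ that agrees with the
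diagonal embedding on the generators. As their images are unitary, the
generators belong to its multiplicative domain. The map is therefore
equal to the diagonal embedding, which is the assertion of the theorem.
\end{proof}

\section{DCEP, QWEP and the Kirchberg Conjecture}\label{s_kc}

In this section we draw the consequences of Theorem \ref{th_main} for
tensor products. The first one shows that, in (\ref{eq_dcep}), the
identity of $\cl C$ may be replaced by a much weaker map.

\begin{thm}\label{th_dcep}
Let $\Phi:\cl A\to\cl C$ be a u.c.p.\ map such that $\lambda\circ\Phi$ is
not weakly nuclear.
\begin{enumerate}
\item If $\cl T$ is an operator system and
$\Phi\otimes\id:\cl A\otimes_{\min}\cl T\to\cl C\otimes_{\max}\cl T$ is
completely positive, then $\cl T$ has the DCEP. This applies in particular
if $\cl A\otimes_{\min}\cl T=\cl A\otimes_{\max}\cl T$.
\item $\cl A$ is not QWEP.
\item $\cl A$ is not exact.
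\end{enumerate}
\end{thm}
\begin{proof}
Let $\alpha_\nu$ and $\Theta_\nu$ be as in Theorem \ref{th_main}.

(1) Since $\Theta_\nu$ is built from $\Phi$, the map
$(\Theta_\nu\circ\alpha_\nu)\otimes\id$ is the composition of completely
positive maps
\[
\cl C\otimes_{\min}\cl T\longrightarrow M_K(\cl A)\otimes_{\min}\cl T
\xrightarrow{\ \Phi^{(K)}\otimes\id\ }M_K(\cl C)\otimes_{\max}\cl T
\longrightarrow\cl C\otimes_{\max}\cl T .
\]
These compositions converge to the identity on each elementary tensor, and
the positive cones of $\cl C\otimes_{\max}\cl T$ are closed. Hence
$\cl C\otimes_{\min}\cl T=\cl C\otimes_{\max}\cl T$, and (\ref{eq_dcep})
applies.

\smallskip

(2) If $\cl A$ is QWEP, then so is $\cl D=\prod_\nu M_{k_\nu}(\cl A)$. Let
$\alpha=(\alpha_\nu):\cl C\to\cl D$, and define a u.c.p.\ map
$\Theta:\cl D\to\cl C^{**}$ by taking the weak* limit of
$\Theta_\nu(x_\nu)$ along a free ultrafilter. Then $\Theta\circ\alpha$ is
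the inclusion of $\cl C$ into $\cl C^{**}$. By the permanence property
recalled in Section \ref{s_prel}, $\cl C$ is QWEP, contrary to Theorem
\ref{th_mip}.

\smallskip

(3) Let $\pi$ be a faithful representation of $\cl C$ on a Hilbert space
$K$. If $\cl A$ is exact, then every u.c.p.\ map from $M_k(\cl A)$ into
$\cl B(K)$ is nuclear, and so
$\pi=\lim_\nu\pi\circ\Theta_\nu\circ\alpha_\nu$ is nuclear. This is
impossible, because $\cl C$ is not exact \cite{wa}.
\end{proof}

Recall that a C*-algebra $\cl B$ has the {\bf lifting property} if every
u.c.p.\ map from $\cl B$ into a quotient C*-algebra has a u.c.p.\ lifting.

\begin{cor}\label{c_lp}
Let $\cl A$ be a QWEP C*-algebra and let $\cl B$ be a C*-algebra with the
lifting property. Then every composition of u.c.p.\ maps
\[
\cl A\xrightarrow{\ \phi\ }\cl B\xrightarrow{\ \psi\ }L(F_\infty)
\]
is weakly nuclear.
\end{cor}
\begin{proof}
Let $T_n$ be the normal u.c.p.\ map on $L(F)$ that multiplies $\lambda_w$ by
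$e^{-|w|/n}$ if $w$ is a word in $s_1,\dots,s_n$ and their inverses, and by
$0$ otherwise. These maps converge to the identity in the point-ultraweak
topology, and by Haagerup's inequality \cite{ha} they take values in
$C^*_r(F)$. Lift $T_n\circ\psi$ to a u.c.p.\ map $\psi_n:\cl B\to\cl C$. By
Theorem \ref{th_dcep}(2), the map
$T_n\circ\psi\circ\phi=\lambda\circ\psi_n\circ\phi$ is weakly nuclear for
every $n$, and hence so is the limit $\psi\circ\phi$.
\end{proof}

The Kirchberg conjecture says that the identity map passes from the
minimal to the maximal tensor product. One might hope to rescue it by
damping the long words in the first factor. A positive definite function
$\varphi$ on $F_n$ with $\varphi(e)=1$ defines a u.c.p.\ map $m_\varphi$ on
$C^*(F_n)$ by $m_\varphi(w)=\varphi(w)w$. We call $\varphi$ {\bf tempered}
if it extends to a state on $C^*_r(F_n)$.

\begin{thm}\label{th_mult}
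Let $2\le n\le\infty$ and let $\varphi$ be a positive definite function on
$F_n$ with $\varphi(e)=1$. The following are equivalent:
\begin{enumerate}
\item $m_\varphi\otimes\id:C^*(F_n)\otimes_{\min}\cl C\to C^*(F_n)\otimes_{\max}\cl C$
is completely positive;
\item $\varphi$ is tempered;
\item $m_\varphi$ is nuclear.
\end{enumerate}
\end{thm}
\begin{proof}
(1)$\Rightarrow$(2). Regard $m_\varphi$ as a map into
$\cl C\supseteq C^*(F_n)$. By Theorem \ref{th_mip}, $\cl C$ does not have
the DCEP, so $\lambda\circ m_\varphi$ is weakly nuclear by Theorem
\ref{th_dcep}(1). Apply Lemma \ref{l_nuc} to $z=\sum_wc_w\,w\otimes w$, where
$\sum_w c_ww\in\bb C[F_n]$. By Fell's absorption principle,
\[
\Big|\sum_wc_w\varphi(w)\Big|\le\|z\|_{\min}=\Big\|\sum_wc_w\lambda_w\Big\| .
\]

(2)$\Rightarrow$(3). The function $\varphi$ is a pointwise limit of convex
combinations of functions $w\mapsto\sum_g\xi(g)\overline{\xi(wg)}$, where
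$\xi\in\ell^2(F_n)$ is a unit vector with finite support $X$. The multiplier
of such a function is the compression of $\lambda$ to $\ell^2(X)$, followed
by the u.c.p.\ map $E_{g,h}\mapsto\overline{\xi(g)}\xi(h)\,gh^{-1}$ on $M_X$.

(3)$\Rightarrow$(1) holds because $M_k\otimes_{\min}\cl C=M_k\otimes_{\max}\cl C$.
\end{proof}

For example, let $n$ be finite and $0<t\le1$. The function
$\varphi(w)=t^{|w|}$ is tempered exactly when $t\le(2n-1)^{-1/2}$
\cite{ha}. The statement of the Kirchberg conjecture, which is the case
$t=1$, thus fails for every $t>(2n-1)^{-1/2}$ and holds for all the
remaining values of $t$.

\section{Groups without Free Subgroups}\label{s_groups}

In this section we construct maps from full group C*-algebras into $\cl C$.
It will be enough to inspect their coefficients at the free generators.

\begin{lemma}\label{l_four}
Let $\Phi:\cl A\to\cl C$ be a u.c.p.\ map and let $x_1,\dots,x_n\in\cl A$ be
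contractions. If $\sum_j|\tau(\Phi(x_j)s_j^{-1})|^2>4$, then
$\lambda\circ\Phi$ is not weakly nuclear.
\end{lemma}
\begin{proof}
Put $c_j=\tau(\Phi(x_j)s_j^{-1})$ and $z=\sum_j\overline{c_j}\,x_j\otimes s_j$.
By \cite[Proposition 1.1]{hp}, for all $a_j\in\cl A$ we have
\[
\Big\|\sum_ja_j\otimes\lambda_{s_j}\Big\|\le
2\max\Big\{\Big\|\sum_ja_j^*a_j\Big\|^{1/2},\ \Big\|\sum_ja_ja_j^*\Big\|^{1/2}\Big\}.
\]
Hence $\|z\|_{\min}\le2(\sum_j|c_j|^2)^{1/2}<\sum_j|c_j|^2$, and $z$ violates
the last inequality of Lemma \ref{l_nuc}.
\end{proof}

An {\bf invariant random forest} on a countable group $G$ is a random
graph without cycles, with vertex set $G$, whose distribution is invariant
under left translation. We write $p(g)$ for the probability that $\{e,g\}$
is an edge. The $\ell^2$-norm of $p$ is the quantity used by Epstein and
Monod \cite{em}. Their argument needs a family of forests on which it is
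unbounded, whereas a single forest suffices for ours.

\begin{prop}\label{p_forest}
Suppose that a countable subgroup of $G$ carries an invariant random forest
with $\sum_gp(g)^2>16$. Then there is a u.c.p.\ map $\Phi:C^*(G)\to\cl C$
such that $\lambda\circ\Phi$ is not weakly nuclear.
\end{prop}
\begin{proof}
There is a conditional expectation from $C^*(G)$ onto the C*-algebra of any
subgroup, so we may assume that the forest is defined on $G$ itself. Orient
its edges by independent fair coin tosses. Assign distinct free generators
$s_g$ of $F$ to the elements $g\ne e$ of $G$, and give an edge oriented from
$g$ to $h$ the label $s_{g^{-1}h}$. If $g$ and $h$ lie in the same tree, let
$c(g,h)\in F$ be the product of the labels along the path from $g$ to $h$,
where a label is inverted if its edge is traversed backwards. Otherwise let
$c(g,h)=0\in\cl C$. Define $\Phi(g)=\bb E\,c(e,g)\in\cl C$. By invariance,
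$\Phi(g^{-1}h)=\bb E\,c(g,h)$.

If $g$, $h$ and $o$ lie in one tree, then $c(g,h)=c(o,g)^*c(o,h)$. Every
matrix $(c(g_i,g_j))_{i,j}$ is therefore a direct sum of positive matrices.
Thus $\Phi$ is a positive definite function with $\Phi(e)=1$, and it extends
to a u.c.p.\ map on $C^*(G)$. Finally, $\tau(\Phi(g)s_g^{-1})$ is the
probability that $c(e,g)=s_g$, which is at least $p(g)/2$. Now apply Lemma
\ref{l_four}.
\end{proof}

We next describe the three families of groups that we shall treat.

The {\bf free Burnside group} $B(m,n)$ is the quotient of $F_m$ by the
subgroup generated by all $n$-th powers. For odd $n\ge665$ and $m\ge2$ we
use two classical facts. By the Novikov--Adian theory \cite{ad}, a non-empty
reduced word that is trivial in $B(m,n)$ contains a non-empty subword of the
form $u^9$. By a theorem of Shirvanyan \cite{sh}, $B(m,n)$ embeds into
$B(2,n)$.

Let $d(G)$ denote the least number of generators of $G$. We say that a
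finitely generated residually finite group $G$ has {\bf positive rank
gradient} if there are $c>0$ and a decreasing sequence of normal subgroups
$G_i$ of finite index, with trivial intersection, such that
$d(G_i)-1\ge c\,[G:G_i]$ for all $i$. Osin \cite{os} and Schlage-Puchta
\cite{sp} constructed torsion groups of this kind.

Let $R\ne\bb Z$ be a unital subring of $\bb R$; such a subring is dense.
{\bf Monod's group} $H(R)$ consists of the homeomorphisms of the real
projective line that fix $\infty$ and are piecewise in ${\rm PSL}_2(R)$,
with finitely many breakpoints, each a fixed point of a hyperbolic element of
${\rm PSL}_2(R)$. It is torsion-free and has no non-abelian free subgroup
\cite{mo}.

\begin{thm}\label{th_groups}
Let $G$ be one of the following groups:
\begin{enumerate}
\item $B(m,n)$, where $m\ge2$ and $n\ge665$ is odd;
\item a finitely generated residually finite group of positive rank gradient;
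\item $H(R)$, where $R\ne\bb Z$ is a unital subring of $\bb R$.
\end{enumerate}
Then the identity of $C^*(F_\infty)$ is a point-norm limit of compositions of
u.c.p.\ maps through matrix algebras over $C^*(G)$. The C*-algebra $C^*(G)$
is neither QWEP nor exact, and every operator system $\cl T$ with
$C^*(G)\otimes_{\min}\cl T=C^*(G)\otimes_{\max}\cl T$ has the DCEP.
\end{thm}
\begin{proof}
By Theorems \ref{th_main} and \ref{th_dcep}, it suffices in each case to find
a u.c.p.\ map $\Phi:C^*(G)\to\cl C$ such that $\lambda\circ\Phi$ is not weakly
nuclear.

\smallskip

(1) The group $B(2,n)$ is a retract of $G$, so $G$ contains $B(M,n)$ for
$M=2^{13}$. The Cayley graph of $B(M,n)$ is a simple graph of degree
$D=2M$, since a word of length one or two contains no ninth power. Declare
its edges open, independently, with probability $t=D^{-1/4}$. Call a path
{\it bad} if its edges are distinct and open, and its label is $u^9$ for some
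non-empty word $u$. Keep the open edges that lie on no bad path. The label of
a cycle is a reduced word that is trivial in the group, and so every open
cycle contains a bad path. The edges that we keep therefore form an invariant
random forest.

A given edge lies on at most $18\,l\,D^l$ paths with a label $u^9$, $|u|=l$.
Given that this edge is open, each of them is bad with probability at most
$t^{9l-1}\le D^{-2l}$. Since $\sum_{l\ge1}18\,l\,D^{-l}<1/2$, each edge is kept
with probability at least $t/2$. Thus
\[
\sum_gp(g)^2\ge Dt^2/4=\sqrt D/4=32,
\]
and Proposition \ref{p_forest} applies.

\smallskip

(2) We use a finite version of the cycle cutting argument from the theory of
cost; compare \cite[Section 28]{km} and \cite{em}. The group $G$ is infinite,
so $[G:G_i]\to\infty$. Fix $N=G_i$ and put $I=[G:N]$. By Schreier's formula,
$N$ has a symmetric generating set $\Sigma$, not containing $e$, with
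$|\Sigma|\le2d(G)I$. Let $X$ be the graph on $N$ with the edges $\{g,gs\}$,
$s\in\Sigma$.

Given $L\ge3$, choose $K=G_j\subseteq N$ containing no non-trivial element of
$\Sigma$-length at most $L$. As $K$ is normal, its non-trivial elements move
every vertex of $X$ a distance greater than $L$. Hence $K$ acts freely on the
vertices and the edges, and the edges of a cycle of length at most $L$ lie in
distinct $K$-orbits. As long as such a cycle remains, delete the $K$-orbit of
one of its edges. The graph stays connected, because the endpoints of each
deleted edge are joined by a translate of the rest of the cycle. After
finitely many steps we reach a connected $K$-invariant spanning subgraph $X_L$
with no cycle of length at most $L$.

The group $K$ is a quotient of the fundamental group of the finite graph
$K\backslash X_L$, which has $[N:K]$ vertices. This graph therefore has at
least $d(K)-1\ge cI\,[N:K]$ edges. Translating $X_L$ by a uniformly
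distributed element of $N/K$, we obtain an $N$-invariant random subgraph of
$X$ in which the expected degree of $e$ is at least $2cI$. A weak* limit point
of the distributions, as $L\to\infty$, is an invariant random forest on $N$ with
$\sum_{s\in\Sigma}p(s)\ge2cI$. By the Cauchy--Schwarz inequality,
\[
\sum_{s\in\Sigma}p(s)^2\ge\frac{4c^2I^2}{|\Sigma|}\ge\frac{2c^2I}{d(G)} .
\]
This exceeds $16$ for large $i$, and Proposition \ref{p_forest} applies.

\smallskip

(3) The group $\Lambda={\rm PSL}_2(R)$ is dense in ${\rm PSL}_2(\bb R)$, and
so it contains a dense free subgroup \cite{bg}. That subgroup has
non-commuting elements $a,b$ arbitrarily close to the identity. The elements
$\gamma_j=b^jab^{-j}$, $1\le j\le5$, freely generate a subgroup $\Gamma$, and
we identify $\gamma_j$ with $s_j$. If $a$ and $b$ are close enough to the
identity, then no $\gamma_j$ has a pole in $[0,1]$, and
\[
c_j=\int_{[0,1]\cap\gamma_j^{-1}[0,1]}\gamma_j'(x)^{1/2}\,dx>0.9,\qquad 1\le j\le5 .
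\]

We claim that each $\gamma=\gamma_j$ agrees on $[0,1]$ with an element $h_j$ of
$G$. The construction is the one used in \cite{mo}. If $\gamma$ fixes $\infty$,
take $h_j=\gamma$. Suppose that $\gamma$ has a pole $x_0<0$. On $(x_0,\infty)$
the function $\gamma(x)-x$ is concave and tends to $-\infty$ at both ends. For a
large integer $N$, the set of $x>x_0$ with $\gamma(x)\ge x-N$ is thus a compact
interval containing $[0,1]$. Its endpoints are the two fixed points of the
hyperbolic element $x\mapsto\gamma(x)+N$ of $\Lambda$. Let $h_j$ equal $\gamma$
on this interval and $x\mapsto x-N$ elsewhere. The case of a pole $x_0>1$ is
symmetric.

For $g\in G$ and all but finitely many $x\in\bb R$, let $c(g,x)$ be the element
of $\Lambda$ that agrees with $g$ near $x$. Then $c(gh,x)=c(g,hx)c(h,x)$ almost
everywhere. Represent $C^*(\Lambda)$ faithfully on a Hilbert space $K$. The
formula
\[
(U_g\eta)(gx)=g'(x)^{-1/2}c(g,x)\eta(x)
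\]
defines a unitary representation of $G$ on $L^2(\bb R,K)$. Compressing it to the
subspace $1_{[0,1]}\otimes K$ gives a u.c.p.\ map $C^*(G)\to C^*(\Lambda)$ with
\[
g\longmapsto\int_{[0,1]\cap g^{-1}[0,1]}g'(x)^{1/2}c(g,x)\,dx .
\]
Let $\Phi$ be its composition with the conditional expectation onto
$C^*(\Gamma)\subseteq\cl C$. Then $\Phi(h_j)=c_js_j$ and $\sum_jc_j^2>4$, so
Lemma \ref{l_four} applies.
\end{proof}

Part (2) includes every finitely generated residually finite group with
positive first $\ell^2$-Betti number, since for such a group
$[G:G_i]\,b_1^{(2)}(G)=b_1^{(2)}(G_i)\le d(G_i)-1$.

By \cite[Corollary 9.6]{kptt}, a C*-algebra has the WEP if it is generated by
the unitaries in an operator subsystem with the DCEP. For each group in Theorem
\ref{th_groups}, the operator system spanned in $C^*(G)$ by $1$, a generating
set and its inverses therefore fails the DCEP. This applies, for instance, to the
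five dimensional operator system given by the two generators of $B(2,665)$.

Our arguments do not reach all non-amenable groups, and we leave the following
question open.

\begin{question}
If $G$ is a discrete group and $C^*(G)$ has the WEP, must $G$ be amenable?
\end{question}

By Proposition \ref{p_forest} and Theorem \ref{th_dcep}, every invariant random
forest on a countable counterexample would have to satisfy $\sum_gp(g)^2\le16$.

\end{document}
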